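\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\disc}{disc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
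\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On Galois groups of integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of integer matrices of height at most $H$ in an arbitrary rational conjugacy class, uniformly in the class and with the optimal power of $H$. This proves a conjecture of Habegger, Ostafe and Shparlinski. We deduce that the number of $n\times n$ integer matrices of height at most $H$ whose characteristic polynomial does not have Galois group $S_n$ is of order $H^{n^2-n+1}\log H$, as conjectured by Anderson and O'Dorney, and that almost all of them have an integer eigenvalue.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$ be an integer. By the height of an integer matrix we mean the largest absolute value of its entries. Let $M_n(H)$ be the number of $A\in\Mat_n(\Z)$ of height at most $H$ whose characteristic polynomial does not have Galois group $S_n$. The obvious examples are the matrices with an integer eigenvalue. Their number $L_n(H)$ is of order $H^{n^2-n+1}\log H$, by Katznelson's count of singular matrices \cite{Katznelson}. For monic polynomials with bounded coefficients, van der Waerden's conjecture, proved by Bhargava \cite{Bhargava}, says that the obvious examples give the true order of magnitude. Anderson and O'Dorney \cite{AO} conjectured the same for matrices, and obtained $M_n(H)\ll H^{n^2-1/2}\log H$ from the large sieve (for earlier work see \cite{Rivin, MW}). Theorem \ref{main} proves their conjecture:
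\begin{equation}\label{intro1}
M_n(H)\asymp H^{n^2-n+1}\log H.
\end{equation}
In fact $M_n(H)\sim L_n(H)$, and for $n\neq 4$ the difference is $O(H^{n^2-n+2/3+\eps})$.

To pass from polynomials to matrices one has to control the number $R_n(H;f)$ of matrices of height at most $H$ with characteristic polynomial $f$. For a fixed irreducible $f$, Eskin, Mozes and Shah \cite{EMS} showed that it grows like $H^{n(n-1)/2}$. Here, however, the coefficients of $f$ are as large as $H$ permits. Habegger, Ostafe and Shparlinski \cite{HOS} conjectured that $R_n(H;f)\leq H^{n(n-1)/2+o(1)}$ uniformly in $f$. This is elementary for $n=2$, while the general uniform bounds known to us have exponent $n^2-O(n)$. We prove (Corollary \ref{fibre}) that
\begin{equation}\label{intro2}
R_n(H;f)\ll H^{n(n-1)/2}(\log H)^{c}
\end{equation}
for all $f$, with constants depending only on $n$. More generally, a rational conjugacy class of dimension $2m$ contains $O(H^m(\log H)^c)$ integer matrices of height at most $H$ (Theorem \ref{class}).

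As in the work of Latimer and MacDuffee \cite{LM}, we view a matrix as a $\Z[x]$-module. It embeds with finite index in the module given by its rational canonical form. Section \ref{CA} contains the algebraic core of the paper, a bound for a weighted count of the finite quotients which arise in this way. In section \ref{classes} we combine it with a volume estimate to obtain (\ref{intro2}). Section \ref{polys} treats Galois groups of polynomials with bounded roots. There we follow Bhargava's strategy \cite{Bhargava}, adding a sieve on the constant term to save a further power of $H$. We prove (\ref{intro1}) in section \ref{matrices}, and section \ref{examples} solves three more counting problems up to powers of $\log H$.

Our account of earlier work on the two conjectures is from memory, and we have not checked whether either has been treated elsewhere in the meantime.

Throughout, $H\geq 2$ unless stated otherwise, and $\eps>0$ is arbitrary. The letter $c$ denotes a positive constant depending only on $n$, and implied constants depend only on $n$ and $\eps$.

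\section{Commutative algebra}\label{CA}

Let $S=\Z[x]$. Let $f_1,\dots,f_r\in S$ be monic non-constant polynomials with $f_{i+1}\mid f_i$ and $\sum_i\deg f_i=n$. Set $M=\bigoplus_{i}S/(f_i)$ and $\mE=\End_S(M)$. For a submodule $I\subset M$ of finite index, restriction embeds $\mE$ in $\Hom_S(I,M)$. Put
$$w(I)=[\Hom_S(I,M):\mE].$$

\begin{thm}\label{algebra}
For $Y\geq 3$ one has $\sum_{[M:I]\leq Y} w(I)^{-1}\ll(\log Y)^c$.
\end{thm}

\begin{rem}
The point is that the bound does not depend on the $f_i$, however deep the congruences between their roots may be. If $r=1$, then $w(I)=[M:I]$ and we are truncating the zeta function of the ring $S/(f_1)$ at $s=1$. For the relation of such zeta functions to orbital integrals see \cite{Yun}. The case $n=1$ shows that a logarithm is necessary.
\end{rem}

The proof rests on two lemmas. The first converts the weights $w(I)^{-1}$ into weights of Cohen--Lenstra type \cite{CL}, and the second makes the resulting sum converge.

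\begin{lemma}\label{weight}
One has $w(I)=\#\Hom_S(M,M/I)$.
\end{lemma}

\begin{proof}
Put $Q=M/I$. Fix $i$ and write $f=f_i$ and $R=S/(f)$. Let $\tau:R\to\Z$ be the coefficient of $x^{\deg f-1}$. The pairing $\tau(ab)$ on $R$ is perfect, since its Gram matrix in the monomial basis is anti-triangular with ones on the anti-diagonal. Hence $R\cong\Hom_\Z(R,\Z)$, and
$$\Hom_S(L,R)\cong\Hom_\Z(L/fL,\Z)$$
functorially in the $S$-module $L$. The group $M/fM=\bigoplus_jS/(f_{\max(i,j)})$ is free. The map $I/fI\to M/fM$ is an isomorphism after tensoring with $\Q$, and its cokernel is $Q/fQ$. Therefore
$$[\Hom_S(I,R):\Hom_S(M,R)]=\#Q/fQ=\#Q[f]=\#\Hom_S(R,Q).$$
Now take the product over $i$.
\end{proof}

\begin{lemma}\label{translate}
Let $G$ be a finite abelian group of exponent $p^a>1$, with $p$ prime. The proportion of $\phi\in\End(G)$ with $f_1(\phi)=0$ is at most $np^{-\lceil a/n\rceil}$.
\end{lemma}

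\begin{proof}
Choose $g\in G$ and a homomorphism $\lambda:G\to\Z/p^a$ with $\lambda(g)=1$. Fix $\phi$. The function $t\mapsto\lambda(f_1(\phi+t)g)$ on $\Z$ is the reduction of a monic polynomial $F\in\Z[t]$ of degree $\deg f_1\leq n$. If $p^a\mid F(t)$, then $v_p(t-\beta)\geq a/n$ for some root $\beta\in\overline{\Q}_p$ of $F$. Two integers $t$ with the same $\beta$ are congruent modulo $p^{\lceil a/n\rceil}$. So the bound holds on each coset of the subgroup of scalars in $\End(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebra}]
For a finite $S$-module $Q$, the number of $I$ with $M/I\cong Q$ is the number of surjections $M\to Q$ divided by $\#\Aut_S(Q)$. By Lemma \ref{weight} these $I$ contribute at most $1/\#\Aut_S(Q)$ to the sum. A module $Q$ which occurs is an abelian group $G$ with at most $n$ generators, together with an endomorphism killed by $f_1$. By the orbit-stabilizer formula our sum is therefore at most $\sum_{\#G\leq Y}\rho(G)$, where $G$ runs over the isomorphism classes of such groups and
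$$\rho(G)=\frac{\#\{\phi\in\End(G): f_1(\phi)=0\}}{\#\Aut(G)}.$$
The function $\rho$ is the product of its values on the Sylow subgroups. With $s=1/\log Y$ we get the upper bound
$$e\prod_p\ \sum_{G\text{ a $p$-group}}\rho(G)(\#G)^{-s}.$$

For a $p$-group $G$ with at most $n$ generators, the quotient of $\End(G)$ by its radical is a product of matrix algebras over $\F_p$ whose sizes add up to at most $n$. Thus $\#\End(G)\leq2^n\#\Aut(G)$. At most $(a+1)^{n-1}$ such groups have exponent $p^a$. By Lemma \ref{translate} the factor at $p$ is at most
$$1+2^nn\,p^{-s}\sum_{a\geq1}(a+1)^{n-1}p^{-\lceil a/n\rceil}\leq1+cp^{-1-s}.$$
So the product is at most $\zeta(1+s)^c\ll(\log Y)^c$.
\end{proof}

\section{Integer matrices in a conjugacy class}\label{classes}

Write $\|A\|=\tr(A^tA)^{1/2}$. This norm is comparable to the height. Let $\mC\subset\Mat_n(\Q)$ be a conjugacy class under $\GL_n(\Q)$. Let $k$ be the dimension of the algebra of matrices commuting with an element of $\mC$. The class has even dimension $n^2-k=2m$.

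\begin{thm}\label{class}
The number of $A\in\mC\cap\Mat_n(\Z)$ with $\|A\|\leq H$ is $O(H^m(\log H)^c)$, uniformly in $\mC$.
\end{thm}

One always has $k\geq n$, and only $O(1)$ classes share a characteristic polynomial. So the theorem has the following consequence.

\begin{cor}\label{fibre}
For every monic $f\in\Z[x]$ of degree $n$ one has $R_n(H;f)\ll H^{n(n-1)/2}(\log H)^c$.
\end{cor}

\begin{rem}
The exponent of $H$ in the corollary is attained for each irreducible $f$ by \cite{EMS}, and for each $f$ with integer roots by triangular matrices.
\end{rem}

We first estimate a volume. Let $\mO\subset\Mat_n(\R)$ be a real conjugacy class of dimension $2m$. It carries the invariant symplectic form
\begin{equation}\label{form}
\omega_A([\xi,A],[\eta,A])=\tr(A[\xi,\eta])=\tr(\xi\,[\eta,A])
\end{equation}
and the measure $\mu=|\omega^m/m!|$, which is the unit mass if $m=0$. Adding a scalar matrix preserves $\mu$, and dilating by $t>0$ multiplies it by $t^m$.

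\begin{prop}\label{volume}
For all $\mO$ and all $H>0$ one has $\mu\{A\in\mO:\|A\|\leq H\}\ll H^m$.
\end{prop}

For regular semisimple classes this goes back to Harish-Chandra \cite{HC}. We reduce the general case to the following one by the usual parabolic descent.

\begin{lemma}\label{complex}
Proposition \ref{volume} holds for $\mO=\{J\in\Mat_{2h}(\R):J^2=-1\}$, where $m=h^2$.
\end{lemma}

\begin{proof}
Write $J=\left(\begin{smallmatrix}a&b\\y&d\end{smallmatrix}\right)$ in $h\times h$ blocks. Outside a null set $y$ is invertible, and then
$$b=-(1+a^2)y^{-1},\qquad d=-yay^{-1}.$$
Conjugation by $\left(\begin{smallmatrix}1&u\\0&v\end{smallmatrix}\right)$ sends $(a,y)$ to $(a+uy,vy)$. This action is transitive on pairs with $y$ invertible, so $\mu$ is a constant multiple of $|\det y|^{-h}\,da\,dy$.

Let $y_1\geq\dots\geq y_h>0$ be the singular values of $y$. The image of $|\det y|^{-h}dy$ in these coordinates is a constant multiple of
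$$\prod_{i<j}\frac{y_i^2-y_j^2}{y_iy_j}\prod_i\frac{dy_i}{y_i}\leq\prod_{i<j}\frac{y_i}{y_j}\prod_i\frac{dy_i}{y_i}.$$
To estimate the integral over $a$ we may take $y$ diagonal, after conjugating by a block diagonal orthogonal matrix. If $\|J\|\leq H$, then the blocks $y$, $a$, $d$, $b$ give respectively
$$y_1\leq H,\qquad |a_{ij}|\leq H,\qquad |a_{ij}|\leq Hy_j/y_i,\qquad |1+(a^2)_{hh}|\leq Hy_h.$$
Once the other entries of $a$ are fixed, the last condition confines $a_{hh}$ to a set of measure $O(\sqrt{Hy_h})$. Hence $a$ lies in a set of volume
$$\ll H^{h^2}(y_h/H)^{1/2}\prod_{i<j}y_j/y_i.$$
The lemma follows because the integral of $(y_h/H)^{1/2}\prod_idy_i/y_i$ over the region $H\geq y_1\geq\dots\geq y_h>0$ equals $2^h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{volume}]
Fix $A\in\mO$. Let $\R^n=\bigoplus V_i$ be its primary decomposition, with $V_i$ attached to the irreducible real polynomial $\pi_i$. Consider the flag formed by the subspaces
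$$V_1\oplus\dots\oplus V_{i-1}\oplus\ker\pi_i(A)^j.$$
After an orthogonal conjugation its stabilizer $P$ is a group of block upper triangular matrices. Let $L$ be the block diagonal subgroup, $\fp$ the Lie algebra of $P$, and $\fn$ the space of strictly block upper triangular matrices. The centralizer $Z$ of $A$ lies in $P$, so $\mO$ is a fibre bundle over $\GL_n(\R)/P$ whose fibre is the $P$-orbit of $A$.

Let $A_L$ be the block diagonal part of $A$. Let $\mO_L$ be its $L$-orbit, of dimension $2m_L$ and with measure $\mu_L$. Each block of $A_L$ is killed by some $\pi_i$. It is thus a scalar, or of the form $\alpha+\beta J$ with $\beta>0$ and $J^2=-1$. By Lemma \ref{complex} the ball of radius $H$ has $\mu_L$-measure $O(H^{m_L})$.

If the blocks have sizes $\kappa_{ij}\deg\pi_i$, then $Z$ and the centralizer of $A_L$ in $L$ both have dimension $\sum_{i,j}\kappa_{ij}^2\deg\pi_i$. It follows that $m=m_L+\dim\fn$, and that the $P$-orbit of $A$ is open in $\mO_L+\fn$.

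At a point of this orbit the tangent space of $\mO$ has a filtration with graded pieces $\fn$, the tangent space of $\mO_L$, and $\Mat_n(\R)/\fp$. By (\ref{form}) the piece $\fn$ is orthogonal to the tangent space of the fibre, it is paired with $\Mat_n(\R)/\fp$ by the trace, and the form induced on the middle piece is that of $\mO_L$. So along this fibre $\mu$ is the product of Lebesgue measure on $\fn$, of $\mu_L$, and of a density on $\Mat_n(\R)/\fp$ depending only on $P$. The orthogonal group is transitive on the compact base and preserves both $\mu$ and the norm. Hence the measure we want is $O(H^{\dim\fn}H^{m_L})$. There are only finitely many possibilities for $P$, so the constant depends only on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Let $\mA$ be the set to be counted, which we may assume to be non-empty. Then the invariant factors $f_1,\dots,f_r$ of $\mC$ lie in $\Z[x]$ and have coefficients $O(H^n)$. Form $M$ and $\mE$ as in section \ref{CA}. Identify $M$ with $\Z^n$ by the monomial bases, and let $A_0\in\mC$ be the matrix of $x$. Then $\mE$ is the lattice of integer matrices commuting with $A_0$. It has rank $k$.

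For $A\in\mA$ put
$$\mL_A=\{X\in\Mat_n(\Z):A_0X=XA\}.$$
This is a lattice of rank $k$ on which the determinant does not vanish identically. Its defining equations have coefficients $O(H^n)$, so its covolume in its real span is at most $H^{O(1)}$. Choose a basis $X_1,\dots,X_k$ with $\prod\|X_i\|\asymp\covol\mL_A$. As $\|X_i\|\geq1$, there is a number $T=H^{O(1)}$, independent of $A$, with $T\geq2nk\|X_i\|$ for all $i$.

Consider the matrices $\sum t_iX_i$ with integers $|t_i|\leq T/(k\|X_i\|)$. Each $t_i$ takes more than $2n$ values and the determinant has degree $n$, so at most half of these matrices are singular. Therefore
\begin{equation}\label{many}
\#\{X\in\mL_A:\det X\neq0,\ \|X\|\leq T\}\gg T^k/\covol\mL_A.
\end{equation}
For such an $X$, the lattice $I=X\Z^n$ is a submodule of $M$ of index at most $T^n$, and $\mL_A=\Hom_S(I,M)X$. Define $\nu(X)=\covol(\mE X)$ for all $X\in\GL_n(\R)$. Then $\covol\mL_A=\nu(X)/w(I)$. Put
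$$\Omega(H,T)=\{X\in\GL_n(\R):\|X^{-1}A_0X\|\leq H,\ \|X\|\leq T\}.$$
Since $X$ determines $A$, the inequality (\ref{many}) gives
\begin{equation}\label{unfold}
\#\mA\ll T^{-k}\sum_{[M:I]\leq T^n}\frac1{w(I)}\sum_{\substack{X\in\Omega(H,T)\\X\Z^n=I}}\nu(X).
\end{equation}

Fix a neighbourhood $U$ of $1$ in $\GL_n(\R)$ such that $UU^{-1}\cap\GL_n(\Z)=\{1\}$, and such that $u$ and $u^{-1}$ have operator norm at most $2$ for $u\in U$. The matrices $X$ in the inner sum of (\ref{unfold}) lie in one coset $X_0\GL_n(\Z)$. So the sets $XU$ are disjoint. They are contained in $\Omega(4H,2T)$, and $\nu(Xu)\asymp\nu(X)$ for $u\in U$. Hence the inner sum is
\begin{equation}\label{integral}
\ll\int_{\Omega(4H,2T)}\nu(X)\,d^\times X,\qquad d^\times X=|\det X|^{-n}dX.
\end{equation}

We integrate along the fibres of the map $\pi(X)=X^{-1}A_0X$ onto the real class $\mO$ of $A_0$. In the tangent space at $X$ the measure $d^\times X$ gives the lattice $\Mat_n(\Z)X$ covolume one. The fibre through $X$ is open in the real span of $\mE X$, where the Euclidean measure $\vol_k$ gives $\mE X$ covolume $\nu(X)$. Finally,
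$$(\pi^*\omega)(\xi X,\eta X)=\tr(A_0[\xi,\eta]).$$
This is a non-degenerate alternating form with integer values on the free group $\Mat_n(\Z)/\mE$. The absolute value $\delta$ of its Pfaffian is thus at least $1$. Comparing the three covolumes, we see that the integral in (\ref{integral}) equals
$$\delta^{-1}\int_{\mO}\vol_k\bigl(\Omega(4H,2T)\cap\pi^{-1}(A)\bigr)\,d\mu(A).$$
The integrand is $O(T^k)$ and vanishes unless $\|A\|\leq4H$. By Proposition \ref{volume} the integral is $O(T^kH^m)$. We insert this in (\ref{unfold}) and apply Theorem \ref{algebra} with $Y=T^n$.
\end{proof}

\section{Galois groups of polynomials with bounded roots}\label{polys}

In this section $n\geq3$ and $N=n(n+1)/2$. Let $\mP(H)$ be the set of
$$f=x^n+a_1x^{n-1}+\dots+a_n\in\Z[x]$$
whose roots all have absolute value at most $H$. Then $a_i\ll H^i$, so $\#\mP(H)\ll H^N$. By the size of an algebraic integer we mean the largest absolute value of its conjugates. We call a quartic \emph{symmetric} if a rational translation of $x$ makes it an even polynomial.

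\begin{thm}\label{poly}
The number of $f\in\mP(H)$ which have no integer root, do not have Galois group $S_n$, and are not symmetric quartics is $O(H^{N-n+2/3+\eps})$.
\end{thm}

The main case is that of an irreducible $f$ whose Galois group is primitive and different from $S_n$. We call such an $f$, and the field $K_f=\Q[x]/(f)$, \emph{exceptional}. By Jordan's theorem the group then contains no transposition. We begin with large discriminants.

\begin{prop}\label{large}
Fix $\kappa>0$. The number of exceptional $f\in\mP(H)$ with $|\disc K_f|\geq\kappa H^{2n-2}$ is $O_\kappa(H^{N-n+2/3+\eps})$.
\end{prop}

We shall use three standard facts.
\begin{enumerate}
\item[(a)] Let $\Sigma\subset\Z^d$ lie in a cube of side $L\geq2$. If $\Sigma$ omits at least $\eta\ell^d$ classes modulo $\ell$ for each of $q$ primes $\ell\leq L^{1/2}$, then $\#\Sigma\ll_{d,\eta}L^d/(1+q)$. This is the large sieve (\cite{Serre}, Chapter 10).
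\item[(b)] Let $W\to\Aff^d$ be a morphism of varieties over $\Q$ with finite fibres and no rational section. The integer points in the image of $W(\Q)$ omit a positive proportion of the classes modulo $\ell$, for a set of primes $\ell$ of positive density (\cite{Serre}, section 3.6). By (a), any cube of side $L$ contains $O_W(L^{d-1/2}\log L)$ of them.
\item[(c)] Let $\ell>n$ be prime, and let $g\in\F_\ell[x]$ have degree $n$ and $n-1$ distinct critical values. Then $g+t$ has Galois group $S_n$ over $\overline{\F}_\ell(t)$ (\cite{BSD}; \cite{Serre}, section 4.4). By the Chebotarev theorem for function fields, $g+t$ is a product of an irreducible quadratic and distinct linear factors for $\binom n2\ell/n!+O(\ell^{1/2})$ values $t\in\F_\ell$.
\end{enumerate}

The \emph{index} of a polynomial over a field is its degree minus its number of distinct roots in an algebraic closure. The next lemma, like the use of the double discriminant below, comes from \cite{Bhargava}.

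\begin{lemma}\label{index}
Let $p>n$ be prime and let $1\leq j\leq n-1$. There are $O(1)$ monic polynomials of degree $n$ over $\F_p$ with index at least $j$ and given coefficients $a_1,\dots,a_{n-j}$.
\end{lemma}

\begin{proof}
Write the polynomial as $\prod_{i=1}^r(x-u_i)^{e_i}$ with distinct $u_i$ and $r\leq n-j$. There are $O(1)$ choices for $r$ and the $e_i$. The given coefficients determine $\sum_ie_iu_i^l$ for $1\leq l\leq r$. The Jacobian of these $r$ equations is $r!\prod e_i$ times a Vandermonde determinant, and is non-zero. So $(u_i)$ is an isolated solution, and by B\'ezout's theorem there are at most $r!$ of these.
\end{proof}

Put $g=f-a_n$ and define
$$\Delta(g)=\disc_t\disc_x(g+t)\in\Z[a_1,\dots,a_{n-1}].$$
Here $\disc_x(g+t)=\pm n^n\prod_\beta(t+g(\beta))$, with $\beta$ running over the roots of $g'$. In characteristic zero or greater than $n$, the following are therefore equivalent: $\Delta(g)=0$; the polynomial $g$ has fewer than $n-1$ critical values; some $g+t$ has index at least $2$.

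\begin{lemma}\label{degenerate}
There are $O(H^{N-n+1/2}\log H)$ exceptional $f\in\mP(H)$ with $\Delta(g)=0$.
\end{lemma}

\begin{proof}
If $a_i$ is given weight $i$, then $\Delta$ is homogeneous, and $\Delta(x^n+x)\neq0$. So the leading coefficient of $\Delta$ as a polynomial in $a_{n-1}$ is a non-zero constant. The hypersurface $\Delta=0$ in $\Aff^{n-1}$ is $W_1\cup W_2$. Here $W_1$ is the closure of the set of $g$ such that some $g+t$ is divisible by the cube of a linear polynomial. The variety $W_2$, present for $n\geq4$, is defined likewise with the square of a quadratic. Both are closures of images of affine spaces, so they are absolutely irreducible and defined over $\Q$.

If $n=3$ and $g\in W_1$, then $f$ is a rational translate of a pure cubic, which has group $S_3$ when irreducible. If $n=4$ and $g\in W_2$, then $f$ is symmetric, hence reducible or imprimitive. Neither kind is exceptional. We are left with $W_1$ for $n\geq4$ and $W_2$ for $n\geq5$.

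We claim that in these cases the projection of $W_i$ to the coordinates $a_1,\dots,a_{n-2}$ has no rational section. By the remark on the leading coefficient, a section would be given by a polynomial. Its graph would be all of $W_i$, so the projection would be injective. Now $W_i$ is stable under $g(x)\mapsto\zeta^{-n}g(\zeta x)$. For $\zeta^{n-2}=1$ this sends $x^n+sx^2+ax$ to $x^n+sx^2+\zeta^{-1}ax$. So it suffices to find a point of this shape on $W_i$ with $a\neq0$.

For $W_1$, subtract from $x^n$ its remainder modulo $(x-1)^3$ and drop the constant term. This gives $a=n(n-2)$. For $W_2$, the coefficient of $x^3$ in the remainder of $x^n$ modulo $(x-1)^2(x-z)^2$ is
$$\sum_{j=0}^{n-3}(j+1)(n-2-j)z^j.$$
Its $n-3$ roots have sum $-2(n-3)/(n-2)$, so for $n\geq5$ it has a root $z\neq-1$. For this $z$ we obtain a polynomial $F=x^n+sx^2+ax+t$ divisible by $(x-1)^2(x-z)^2$. Then
$$nF-xF'=(n-2)sx^2+(n-1)ax+nt$$
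is a non-zero multiple of $(x-1)(x-z)$, whence $a\neq0$. This proves the claim.

Cover the range of $(a_1,\dots,a_{n-2})$ by cubes of side $H$. By (b) there are $O(H^{N-2n+1/2}\log H)$ possible tuples. Each allows $O(1)$ values of $a_{n-1}$ and $O(H^n)$ values of $a_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
By Lemma \ref{degenerate} we may assume that $\Delta(g)\neq0$. Put $K=K_f$. A prime $p>n$ is at most tamely ramified in the Galois closure of $K$, so $n-v_p(\disc K)$ is the number of cycles of a generator of inertia. As there are no transpositions, $v_p(\disc K)\neq1$. The same number $n-v_p(\disc K)$ is the sum of the residue degrees of the primes above $p$, which bounds the number of distinct roots of $f$ modulo $p$. So $f$ modulo $p$ has index at least $v_p(\disc K)$.

For $1\leq j\leq n-1$ let $C_j$ be the product of the primes $p>n$ with $v_p(\disc K)\geq j$. Put $C=C_1=C_2$. The primes $p\leq n$ contribute a bounded factor to the discriminant, so
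\begin{equation}\label{product}
C_1C_2\cdots C_{n-1}\gg_\kappa H^{2n-2}.
\end{equation}
Also $C\leq|\disc f|\leq H^{O(1)}$. By Lemma \ref{index}, once $C_j$ and $a_1,\dots,a_{n-j}$ are given, the coefficient $a_{n+1-j}$ lies in one of $O(H^\eps)$ classes modulo $C_j$.

Suppose first that $C\geq H^{n-4/3}$. There are $O(H^{N-n})$ choices for $g$. Since $C$ divides the non-zero integer $\Delta(g)$, there are then $O(H^\eps)$ choices for $C$ and for the class of $a_n$ modulo $C$. In this class $a_n$ runs through a progression with $O(H^{4/3})$ terms. Since the Galois group has no transposition, $f$ cannot have the factorization described in (c) modulo any prime. Only $O(\log H)$ primes divide $\Delta(g)$. We apply (c) to the other large primes $\ell\leq H^{2/3}$, none of which divides $C$. By (a), only $O(H^{2/3}\log H)$ terms of the progression remain. This case contributes $O(H^{N-n+2/3+\eps})$.

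Suppose now that $C<H^{n-4/3}$. For each $C$ there are $O(H^\eps)$ tuples $(C_j)$. Choosing the coefficients in order, we find that each tuple arises from $O(H^{N+\eps}/\Pi)$ polynomials, where
$$\Pi=\prod_{j=1}^{n-1}\min(C_j,H^{n+1-j}).$$
We claim that $\Pi\gg_\kappa CH^{n-2/3}$. If $C_j\leq H^{n+1-j}$ for all $j$, this follows from (\ref{product}). Otherwise $C_j>H^{n+1-j}$ for some $j$. Necessarily $3\leq j\leq n-1$, so $n\geq4$. The first factor of $\Pi$ is $C$, and the factors with indices $2,\dots,j$ are each at least $H^{n+1-j}$. Hence
$$\Pi/C\geq H^{(j-1)(n+1-j)}\geq H^{2(n-2)}\geq H^n,$$
and the claim holds again. Summing over $C$, we obtain $O_\kappa(H^{N-n+2/3+\eps})$ polynomials in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
We first count the exceptional $f$. For an exceptional field $K$ let $\lambda\geq1$ be the least size of an irrational algebraic integer $\alpha\in K$. Since the group is primitive, $K=\Q(\alpha)$. With respect to size, the first successive minimum of the ring of integers is $1$ and the others are at least $\lambda$. By Minkowski's second theorem $|\disc K|\gg\lambda^{2n-2}$. Moreover, if $\lambda\leq H$, then $K$ has $O(H^n\lambda^{1-n})$ integers of size at most $H$.

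If $L\leq\lambda<2L$, then the numbers $\alpha+t$ with $t\in\Z$ and $0\leq t\leq L$ have distinct minimal polynomials in $\mP(3L)$. By Proposition \ref{large} there are $O(L^{N-n-1/3+\eps})$ isomorphism classes of such fields. Let $L$ run over the powers of $2$ up to $H$. As $N\geq2n$, the number of exceptional $f\in\mP(H)$ is
$$\ll H^n\sum_LL^{N-2n+2/3+\eps}\ll H^{N-n+2/3+\eps}.$$

Next, a reducible $f$ without an integer root has factors of degrees $k$ and $n-k$ with $2\leq k\leq n-2$. Counting the factors gives $O(H^{N-k(n-k)})=O(H^{N-n})$ polynomials.

Finally let $f$ be irreducible with an imprimitive group. Choose a minimal subfield $F\neq\Q$ of $K_f$, of degree $k$, and write $n=kl$. Then $k,l\geq2$. A root of $f$ has minimal polynomial $x^l+\beta_1x^{l-1}+\dots+\beta_l$ over $F$, and this determines $f$. Each $\beta_i$ is an algebraic integer of size $O(H^i)$. Some $\beta_j$ is irrational and hence generates $F$. There are $O(H^{jk(k+1)/2})$ choices for it. Each other $\beta_i$ then has $O(H^{ik})$ choices, uniformly in $F$, because a non-zero algebraic integer has size at least $1$. The total exponent is
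$$\frac{kl(l+1)}2+\frac{jk(k-1)}2\leq\frac n2(k+l)\leq n+\frac{n^2}4.$$
For $n\geq6$ this is at most $N-n$.

There remains $n=4$. If $\beta_1\in\Z$, then $f$ is a polynomial in $x^2+\beta_1x$, so it is symmetric. Otherwise $d=|\disc F|$ is $O(H^2)$, and $F$ has $O(H^{2i}d^{-1/2})$ integers of size $O(H^i)$ for $i=1,2$. This gives $\ll\sum_dH^6/d\ll H^6\log H$ polynomials, which suffices since $N-n=6$.
\end{proof}

\section{Galois groups of matrices}\label{matrices}

Recall that $L_n(H)$ counts the matrices of height at most $H$ with an integer eigenvalue, and $M_n(H)$ those whose Galois group is not $S_n$.

\begin{thm}\label{main}
For every $n\geq2$ one has
$$0\leq M_n(H)-L_n(H)\ll\begin{cases}H^{n^2-n+2/3+\eps}&\text{if }n\neq4,\\H^{13}&\text{if }n=4.\end{cases}$$
Consequently $M_n(H)\sim L_n(H)\asymp H^{n^2-n+1}\log H$.
\end{thm}

\begin{proof}
By \cite{Katznelson} the number of singular matrices of height at most $H$ is of order $H^{n^2-n}\log H$. A matrix counted by $L_n(H)$ is the sum of a scalar and a singular matrix, both of height $O(H)$, and it has at most $n$ such expressions. Conversely, every such sum with terms of height at most $H/2$ is counted. This gives the order of $L_n(H)$.

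For $n=2$ one has $M_2(H)=L_2(H)$. For $n\geq3$ we apply Theorem \ref{poly} to $\mP(nH)$ and multiply by the bound of Corollary \ref{fibre}. Since $N+n(n-1)/2=n^2$, the result is $O(H^{n^2-n+2/3+\eps})$. This covers everything except the $4\times4$ matrices $A$ whose characteristic polynomial is symmetric.

For such an $A$ put $A_1=4A-\tr A$. Its eigenvalues come in opposite pairs, so $\tr A_1^3=0$. Write
$$A_1=\begin{pmatrix}-\tr B&u^t\\v&B\end{pmatrix},\qquad B'=B-\tr B,$$
with $u,v\in\Z^3$. The matrix $B'$ determines $B$, and
$$\tr A_1^3=\tr B^3-(\tr B)^3+3u^tB'v.$$
For fixed $B$ and $v$, the difference of two solutions $u$ solves $u^tB'v=0$. So the number of $A_1$ is at most the number of integer triples $(u,B',v)$ of height $O(H)$ with $u^tB'v=0$.

There are $O(H^{12})$ triples with $u=0$ or $v=0$. Otherwise let $u_0$ and $v_0$ be primitive vectors proportional to $u$ and $v$. Then $B'$ lies in a lattice of rank $8$ and covolume $\|u_0\|\|v_0\|$. This lattice has $8$ independent vectors of length $O(H)$, found among the matrices with a single non-zero column orthogonal to $u_0$ or a single non-zero row orthogonal to $v_0$. So there are $O(H^8/(\|u_0\|\|v_0\|))$ choices for $B'$. Since
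$$\sum_{u}\|u_0\|^{-1}\ll H\sum_{\|u_0\|\ll H}\|u_0\|^{-2}\ll H^2,$$
the total is again $O(H^{12})$. As $A$ is determined by $A_1$ and $\tr A$, there are $O(H^{13})$ such matrices.
\end{proof}

\section{Further examples}\label{examples}

Corollary \ref{fibre} turns any count of characteristic polynomials into an upper bound for matrices. In each of the following cases block triangular matrices show that the resulting power of $H$ is the right one.

\begin{example}[Integral spectrum]
There are $O(H^n)$ polynomials in $\mP(nH)$ whose roots are all integers. Hence the number of matrices of height at most $H$ with integral spectrum is
$$O\bigl(H^{n(n+1)/2}(\log H)^c\bigr).$$
Triangular matrices with distinct diagonal entries give $\gg H^{n(n+1)/2}$ examples. The same two bounds therefore hold for the matrices which are diagonalizable over $\Q$, whose proportion was studied in \cite{HLM, MW}.
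\end{example}

\begin{example}[Repeated eigenvalues]
A polynomial with a repeated root has the form $g^2h$ with $1\leq\deg g=k\leq n/2$. The number of these in $\mP(nH)$ has exponent at most $\binom{k+1}2+\binom{n-2k+1}2$, which is largest for $k=1$. So the number of matrices of height at most $H$ with a repeated eigenvalue is
$$O\bigl(H^{n^2-2n+2}(\log H)^c\bigr).$$
This also bounds the number which are not diagonalizable over $\C$. Block triangular matrices with first block $\left(\begin{smallmatrix}a&b\\0&a\end{smallmatrix}\right)$, where $b\neq0$, give $\gg H^{n^2-2n+2}$ examples for both problems.
\end{example}

\begin{example}[Reducible elements of $\SL_n(\Z)$]
This problem was considered by Rivin \cite{Rivin}. If $A\in\SL_n(\Z)$, then every monic factor of its characteristic polynomial has constant term $\pm1$. The number of reducible polynomials which occur thus has exponent at most
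$$\max_{1\leq k<n}\left(\binom k2+\binom{n-k}2\right)=\binom{n-1}2.$$
Hence the number of $A\in\SL_n(\Z)$ of height at most $H$ with a reducible characteristic polynomial is
$$O\bigl(H^{(n-1)^2}(\log H)^c\bigr).$$
The group $\SL_{n-1}(\Z)$ has $\asymp H^{(n-1)(n-2)}$ elements of height at most $H$ \cite{DRS}. So the matrices fixing the first basis vector give $\gg H^{(n-1)^2}$ examples.
\end{example}

\end{document}
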